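# The minimal dimension of modules for quantum groups at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the De Concini–Kac–Procesi divisibility conjecture at every root of unity whose order is odd and prime to the bad primes. We then determine exactly when the predicted dimension occurs over every conjugacy class. This settles the quantum analogue of Humphreys' problem on small modules. The small modules are constructed from multiplicity-free primitive ideals in characteristic zero.

## 1. Results

Let $G$ be a simply connected simple complex algebraic group with Lie algebra $\mathfrak g$, maximal torus $T$, root system $\Phi$, root lattice $Q$ and weight lattice $P$. Normalise $(\alpha,\alpha)=2$ for short roots. Throughout, $\epsilon$ is a primitive root of unity of odd order $\ell>1$, with $3\nmid\ell$ in type $G_2$.

Let $U_\epsilon$ be the De Concini–Kac quantum group with generators $E_i,F_i,K_\mu$ ($\mu\in P$). The elements $E_\alpha^\ell,F_\alpha^\ell,K_\mu^\ell$ generate a central subalgebra $Z_0$. Every simple module factors through $U_\eta=U_\epsilon/(\ker\eta)$ for a character $\eta$ of $Z_0$. De Concini, Kac and Procesi [DKP] constructed a map $\pi:\operatorname{Spec}Z_0\to G$. Write $\mathcal C_\eta$ for the conjugacy class of $\pi(\eta)$, and put $d(\eta)=\frac12\dim\mathcal C_\eta$.

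There are two basic problems.

1. **Divisibility** [DKP, §6.8]. Does $\ell^{d(\eta)}$ divide the dimension of every simple $U_\eta$-module?
2. **Small modules** [CS, §3.5]. Is there a $U_\eta$-module of dimension exactly $\ell^{d(\eta)}$? Such a module is called *small*.

**Previous results.** Divisibility was proved for regular classes [DKP2], in type $A$ for prime $\ell$ [Ca], and for spherical classes [CCC]. Kremnizer [Kr] gave an approach for unipotent classes. Sevostyanov [Se] treats all classes under further arithmetic conditions on $\ell$. For his original papers, [CS, Remark 4.5] summarises these conditions as $(\ell,n!)=1$ in the classical and $E$ types of rank $n$.

Small modules were known for special classes, such as the regular ones and those of minimal dimension in classical types [CP]. Carnovale and Simion [CS] reduced their existence to rigid classes under coprimality assumptions, and proved it for $\mathfrak{sl}_{n+1}$ when $(\ell,(n+1)!)=1$. They also found central classes without small modules, and formulated a quantum analogue of Humphreys' conjecture. To my knowledge, no general existence theorem was known outside type $A$.

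Call $\ell$ **good** if it is prime to the bad primes of $\Phi$. This is automatic in classical types. It means $3\nmid\ell$ in exceptional types, and also $5\nmid\ell$ in type $E_8$. Call $\ell$ **very good** if it is also prime to $|P/Q|$. This adds only the condition $(\ell,n+1)=1$ in type $A_n$.

**Theorem A.** *If $\ell$ is good, then $\ell^{d(\eta)}$ divides the dimension of every finite-dimensional $U_\eta$-module.*

**Theorem B.** *Every $U_\eta$ has a small module if and only if $\ell$ is very good. In that case, for every $\eta$,*
$$\min\{\dim V:\ V\ne0\text{ a }U_\eta\text{-module}\}=\ell^{\frac12\dim\mathcal C_\eta}.$$

For a lattice $Q\subset M\subset P$, let $U_\epsilon^M$ be the form with Cartan generators $K_\mu$, $\mu\in M$.

**Corollary C.** *If $\ell$ is good and prime to $|M/Q|$, every reduced algebra $U^M_\eta$ has a small module.*

Divisibility for bad $\ell$ in types $F_4$ and $E_n$ is not treated here.

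**Method.** Premet and Topley [PT] single out the one-dimensional representations of a finite $W$-algebra that are fixed by the component group. By Losev's multiplicity formula, these correspond to *multiplicity-free* primitive ideals: those whose quotient has, to leading order, the size of the coordinate ring of a nilpotent orbit closure. We show that this size bound survives transfer to the quantum group and specialisation to $\epsilon$. There it produces a nonzero algebra of dimension at most $\ell^{2d(\eta)}$ acting irreducibly on a $U_\eta$-module. Multiplicity one is essential, since multiplicity $m$ would bound the dimension of the module only by $\sqrt m\,\ell^{d(\eta)}$.

Theorem A is proved independently, using Hilbert series on one well-chosen orbital variety. Related uses of $K$-theoretic integrality appear in [BMR, Kr].

## 2. Preliminaries

### 2.1. Good primes and $\ell$-characters

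A good prime $p$ divides no nonzero coefficient of a root in a base of $\Phi$. Moreover, $Q/\mathbb Z\Sigma$ has no $p$-torsion for any $\Sigma\subset\Phi$ [SS, I.4].

We use two results of [DKP]; see also [CS, §3].

* Up to isomorphism, $U_\eta$ depends only on $\mathcal C_\eta$.
* For $\tau\in T$, let $\Omega_\tau$ be the set of $\eta$ with $\eta(E_\alpha^\ell)=0$ and $\eta(K_\mu^\ell)=\mu(\tau)$. It is the spectrum of $Z_0^-=\mathbb C[F_\alpha^\ell:\alpha>0]$. The map $\pi$ identifies it with $N^-\tau^2$, where $N^\pm$ are the standard maximal unipotent subgroups. Conjugation by $z\in T$ multiplies the coordinate $F_\alpha^\ell$ by $\alpha(z)^{-1}$.

Fix a class $\mathcal C$ of dimension $2d$, containing an element with Jordan decomposition $s\exp e$, $s\in T$. The group $H=Z_G(s)$ is connected and reductive. Write $\mathfrak h$ for its Lie algebra, $\Phi_H$ for its roots, and $\mathbb O=H\cdot e$. Put
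$$\mathfrak n=\bigoplus_{\alpha\in\Phi_H^+}\mathfrak g_{-\alpha},\qquad
\mathfrak m=\bigoplus_{\alpha\in\Phi^+\setminus\Phi_H}\mathfrak g_{-\alpha}.$$
Then $d=\dim\mathfrak m+\frac12\dim\mathbb O$.

The map $(a,y)\mapsto\exp(a)\,s\exp(y)\exp(-a)$ from $\mathfrak m\times\mathfrak n$ to $N^-s$ is $T$-equivariant and has bijective differential at the origin. A cocharacter of $T$ contracts both spaces, so the map is an isomorphism. Thus, for $\tau^2=s$,
$$\Omega_\tau\cong\mathfrak m\times\mathfrak n,\quad\text{and the class attached to }(a,y)\text{ is that of }s\exp y.\tag{1}$$

### 2.2. Hilbert series

Write $x^\beta$ for the standard basis of $\mathbb Z[Q]$. For $0\ne k\in\mathbb Z[Q]$, substitute $x^\beta\mapsto\exp\beta$ and let $\operatorname{in}(k)$ be the lowest nonzero homogeneous term. It lies in $\operatorname{Sym}_{\mathbb Z}Q$, as one sees by expanding $k$ in the variables $x^{\alpha_i}-1$.

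Consider a polynomial ring with variables of degrees $-\alpha$, for some set of positive roots $\alpha$. For a nonzero finitely generated graded module $X$,
$$\operatorname{in}\Big(\operatorname{ch}X\prod_\alpha(1-x^{-\alpha})\Big)=\sum_Ym_Y(X)\,J_Y.\tag{2}$$
Here $Y$ runs over the top-dimensional components of the support, and $m_Y(X)$ is the generic length. The *multidegree* $J_Y\in\operatorname{Sym}_{\mathbb Z}Q$ has degree $\operatorname{codim}Y$ and is, up to sign, the equivariant class of $Y$ [CG, §6.6].

An *orbital variety* of a nilpotent orbit $\mathbb O'\subset\mathfrak h$ is the closure of a component of $\mathbb O'\cap\mathfrak n$. It has dimension $\frac12\dim\mathbb O'$. The multidegrees of these varieties form a basis of the Springer representation of $\mathbb O'$ [Jo, Ho]. Different orbits give non-isomorphic irreducible representations. Hence:
$$\text{the multidegrees of all orbital varieties in }\mathfrak n\text{ are linearly independent.}\tag{3}$$

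We compute multidegrees in $\Omega_\tau$ using the conjugation action of $T$, so $J_{\mathfrak m\times Y}=J_Y$. The usual grading of $U_\epsilon^-$ restricts on $Z_0^-$ to $\ell$ times this grading. Let $\nu=|\Phi^+|$.

**Lemma 1.** *Let $X\neq0$ be a finitely generated $Q$-graded $U_\epsilon^-$-module whose support over $Z_0^-$ has dimension $m$. Then $k_X=\operatorname{ch}X\prod_{\alpha>0}(1-x^{-\alpha})$ lies in $\mathbb Z[Q]$, the term $\operatorname{in}(k_X)$ has degree $\nu-m$, and*
$$\sum_Ym_Y(X)J_Y=\ell^m\operatorname{in}(k_X).$$

*Proof.* The algebra $U_\epsilon^-$ is an iterated Ore extension in the root vectors. It is therefore Noetherian of finite global dimension. A finite graded free resolution gives $k_X\in\mathbb Z[Q]$.

Split $X$ by cosets of $\ell Q$ and apply (2) over $Z_0^-$. The element
$$\operatorname{ch}X\prod_{\alpha>0}(1-x^{-\ell\alpha})=k_X\prod_{\alpha>0}\frac{1-x^{-\ell\alpha}}{1-x^{-\alpha}}$$
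has initial term $\ell^{\nu-m}\sum m_Y(X)J_Y$. The right side has initial term $\ell^\nu\operatorname{in}(k_X)$. ∎

**Lemma 2.** *Let $\mathcal Y\subset\operatorname{Spec}Z_0^-$ be a closed irreducible $T$-stable subvariety with function field $\mathbb F$. Every finite-dimensional module $\Sigma$ over $U_\epsilon^-\otimes_{Z_0^-}\mathbb F$ satisfies*
$$(\dim_{\mathbb F}\Sigma)\,J_{\mathcal Y}\in\ell^{\dim\mathcal Y}\operatorname{Sym}_{\mathbb Z}Q.$$

*Proof.* Let $\mathbb F_0$ be the graded field obtained by inverting the nonzero homogeneous elements of $\mathbb C[\mathcal Y]$. The algebra $C=U_\epsilon^-\otimes_{Z_0^-}\mathbb F_0$ has finite length as a graded module over itself.

Let $\Sigma_0$ be a graded-simple $C$-module. Then $D=\operatorname{End}_C\Sigma_0$ is a graded division ring, and $C\to\operatorname{End}_D\Sigma_0$ is onto by the graded density theorem. Since $Q$ can be totally ordered, $D$ is a domain. Its central localisation $D\otimes_{\mathbb F_0}\mathbb F$ is a finite-dimensional domain, hence a division algebra. So $\Sigma_0\otimes\mathbb F$ is simple.

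Localising a graded composition series of $C$ shows that every simple $\Sigma$ arises this way. Apply Lemma 1 to $X=U_\epsilon^-v$, with $0\ne v\in\Sigma_0$ homogeneous. This is a $\mathbb C[\mathcal Y]$-module of generic rank $\dim_{\mathbb F}\Sigma$. The case of general $\Sigma$ follows by additivity. ∎

## 3. Proof of Theorem A

Assume that $\ell$ is good. Let $\bar T\subset\bar H$ be the images of $T\subset H$ in the adjoint group, so $X^*(\bar T)=Q$.

By Bala–Carter theory [CM, Ch. 8], we may choose $e\in\mathbb O$ distinguished in a standard Levi subgroup $L\subset\bar H$, with Jacobson–Morozov parabolic $\mathsf P_L\subset L$ containing the negative Borel subgroup of $L$. Then:

* $L_e\subset\mathsf P_L$;
* $\mathsf P_Le$ is dense in the nilradical $\mathfrak v$ of $\operatorname{Lie}\mathsf P_L$, and $\dim Le=2\dim\mathfrak v$;
* $L_e^\circ$ is the product of $T_e=Z(L)^\circ$ and a subgroup of $\exp\mathfrak v$.

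Let $\mathfrak u\subset\mathfrak n$ be the nilradical of $\operatorname{Lie}L+\mathfrak n$. Put
$$\mathsf P=\mathsf P_L\exp\mathfrak u,\qquad Y=\mathsf Pe\subset\mathfrak v\oplus\mathfrak u.$$
Write $\mathsf P=\mathsf M\ltimes\mathsf V$ for the Levi decomposition with $\bar T\subset\mathsf M$.

**Lemma 3.** *We have $\dim Y=\frac12\dim\mathbb O$. The number $a=|\mathsf P_e/\mathsf P_e^\circ|$ is prime to $\ell$. The polynomial $J_{\overline Y}$ is nonzero modulo every prime $p\mid\ell$.*

*Proof.* The tangent space to $Y$ at $e$ is $\mathfrak v\oplus[\mathfrak u,e]$. As an $L$-module, $\mathfrak h=\operatorname{Lie}L\oplus\mathfrak u\oplus\mathfrak u^*$. Hence $\dim\mathbb O=2\dim\mathfrak v+2\dim[\mathfrak u,e]=2\dim Y$.

Projection to $\operatorname{Lie}L$ shows that $\mathsf P_e=L_e\exp(\mathfrak u_e)$. So $a$ divides the product of $|Z(L)/T_e|$ and the order of the component group of $e$ in $L/Z(L)$. The first number is the order of the torsion subgroup of $Q/\mathbb Z\Phi_L$, which is prime to $\ell$. The second involves only bad primes of $L$ [CM, §§6.1, 8.4], and these are bad for $G$.

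Finally, $J_{\overline Y}=J'\prod_{\alpha\in\Phi_{\mathsf M}^+}\alpha$, where $J'$ is the multidegree of $\overline Y$ in $\mathfrak v\oplus\mathfrak u$. Roots are nonzero in $Q/pQ$, so it suffices to treat $J'$. The point $e$ is a smooth $T_e$-fixed point of $\overline Y$. Thus the restriction of $J'$ to $T_e$ is, up to sign, the product of the $T_e$-weights on the normal space $\mathfrak u/[\mathfrak u,e]$.

These weights are nonzero restrictions of roots. Extend a base of $\Phi\cap\mathbb Q\Phi_L$ to a base of $\Phi$. The added simple roots give a basis of $X^*(T_e)=Q/(Q\cap\mathbb Q\Phi_L)$. As $p$ is good, a nonzero restriction of a root is nonzero modulo $p$. So is the product of such restrictions. ∎

Using (1), set
$$\mathcal Y=\mathfrak m\times Y\subset\Omega_\tau,\qquad
\widehat{\mathcal Y}=\mathfrak m\times\mathsf P/\mathsf P_e^\circ.$$
Then $\dim\mathcal Y=d$, and $\widehat{\mathcal Y}\to\mathcal Y$ is a covering of degree $a$. Let $\mathbb F\subset\widehat{\mathbb F}$ be the function fields.

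The algebras $U_\eta$, $\eta\in\mathcal Y$, form a vector bundle with isomorphic fibres. Their radicals are the kernels of the trace forms, so they form a subbundle. Let $\mathcal A$ be the pullback of the quotient bundle to $\widehat{\mathcal Y}$. It is a bundle of semisimple algebras, hence étale locally constant. Its fibres are $\prod_i\operatorname{Mat}_{n_i}(\mathbb C)$, where the $n_i$ are the dimensions of the simple modules over $\mathcal C$.

**Lemma 4.** *The generic fibre of $\mathcal A$ is $\prod_i\operatorname{Mat}_{n_i}(\widehat{\mathbb F})$.*

*Proof.* Choose a subtorus $T'$ with $\bar T=T_e\times T'$. Since
$$\mathsf P/\mathsf P_e^\circ=\mathsf M\times^{T_e}(\mathsf V/\mathsf V_e),$$
the variety $\widehat{\mathcal Y}$ is a $T'$-torsor over a smooth variety $\mathcal X$, which is a bundle of affine spaces over $\bar T\backslash\mathsf M$. Thus $\mathcal X$ maps to the flag variety of $\mathsf M$ by a homotopy equivalence.

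In particular, $\mathcal X$ is simply connected, $H^3(\mathcal X,\mathbb Z)=0$, and $H^2(\mathcal X,\mathbb Z)$ is spanned by classes of algebraic line bundles. The Kummer sequence gives $\operatorname{Br}(\mathcal X)=0$. Therefore every bundle of semisimple algebras on $\mathcal X$ is generically a product of matrix algebras over $\mathbb C(\mathcal X)$.

Let $z\in T'$ act on the degree $\beta$ part of $U_\epsilon$ by $\beta(z)^{-1}$. This gives an action on $\mathcal A$ covering the action of $z^\ell$ on $\widehat{\mathcal Y}$. If $z^\ell=1$, then $z$ acts as conjugation by some $K_\mu$, because $P\to\operatorname{Hom}(Q,\mathbb Z/\ell)$ is onto.

The $K_\mu$ generate a split commutative semisimple algebra, since their $\ell$-th powers are fixed nonzero scalars. Let $\mathbf e_j$ be its primitive idempotents. The action on its centraliser $\bigoplus_j\mathbf e_j\mathcal A\mathbf e_j$ factors through $z\mapsto z^\ell$. This centraliser therefore descends to $\mathcal X$, and is generically split.

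If $\operatorname{Mat}_n(D)$ is a simple factor of the generic fibre of $\mathcal A$, with $D$ a division algebra, then one of its corners cut out by the $\mathbf e_j$ is a nonzero matrix algebra over $D$. Hence $D=\widehat{\mathbb F}$. ∎

By Lemma 4, $\widehat{\mathbb F}^{\,n_i}$ is a module over $U_\epsilon^-\otimes_{Z_0^-}\mathbb F$, of $\mathbb F$-dimension $an_i$. Lemma 2 gives
$$an_iJ_{\overline Y}\in\ell^d\operatorname{Sym}_{\mathbb Z}Q.$$
Lemma 3 now gives $\ell^d\mid n_i$. This proves Theorem A. ∎

## 4. From a multiplicity-free ideal to a quantum module

### 4.1. The classical input

We use the following theorem.

> For every nilpotent orbit $\mathbb O$ in a complex reductive Lie algebra $\mathfrak h$, there is a primitive ideal $I\subset U(\mathfrak h)$ such that $\operatorname{gr}(U(\mathfrak h)/I)$ has support $\overline{\mathbb O}$ and generic length one.

For classical Lie algebras, and for induced orbits in exceptional ones, this follows from [PT, Theorems 2 and 4(i)]. Premet [Pr] proved the remaining rigid cases. The reductive case follows by taking tensor products.

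Fix such an $I$. Let $\Delta^H(\xi)$ be the Verma module of $\mathfrak h$ with highest weight $\xi-\rho_H$. Choose $\lambda$ representing the central character of $I$ and dominant for its integral root system
$$\Psi=\{\alpha\in\Phi_H:\langle\lambda,\alpha^\vee\rangle\in\mathbb Z\}.$$
Set $X^H=\Delta^H(\lambda)/I\Delta^H(\lambda)$, and write
$$[X^H]=\sum_\beta a_\beta[\Delta^H(\lambda-\beta)],\qquad k=\sum_\beta a_\beta x^{-\beta}.$$

The functor $-\otimes_{U(\mathfrak h)}\Delta^H(\lambda)$ is fully faithful on Harish-Chandra bimodules with this right central character [BG, Theorem 5.9]. Consequently $\operatorname{Ann}X^H=I$, and for every finite-dimensional $H$-module $V$,
$$\dim\operatorname{Hom}_H(V,U(\mathfrak h)/I)
=\dim\operatorname{Hom}(V\otimes\Delta^H(\lambda),X^H)
=\sum_\beta a_\beta\dim V_{-\beta}.\tag{4}$$
For the last equality, move $V$ across by adjunction. Then use that $\Delta^H(\lambda)$ is projective and $\dim\operatorname{Hom}(\Delta^H(\lambda),\Delta^H(\xi))=\delta_{\lambda\xi}$.

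The Gelfand–Kirillov dimension of $X^H$ is half that of $U(\mathfrak h)/\operatorname{Ann}X^H$ [Ja, Ch. 10], so it equals $\frac12\dim\mathbb O$. After applying the Chevalley involution, which preserves nilpotent orbits, the support of $\operatorname{gr}X^H$ lies in $\overline{\mathbb O}\cap\mathfrak n$. By (2),
$$\operatorname{in}(k)\text{ is a nonzero combination of multidegrees of orbital varieties of }\mathbb O.\tag{5}$$
Its degree is $\nu-d$.

### 4.2. The quantum highest weight

Until Section 5.3, assume that there is $t\in T$ with
$$t^{2\ell}=s,\qquad\alpha(t)^2=\epsilon^{2(\lambda,\alpha)}\quad(\alpha\in\Psi).\tag{6}$$

Let $R=\mathbb C[[\hbar]]$, $\mathbb K=\mathbb C((\hbar))$ and $q=\epsilon\exp\hbar$. Fix a $|P/Q|$-th root of $q$ in $R$. Let $U_R\subset U_{\mathbb K}$ be the De Concini–Kac algebras with parameter $q$. For $\xi=\lambda+\gamma$ with $\gamma\in P$, let $\Delta^q(\xi)$ be the Verma module of $U_{\mathbb K}$ with highest weight
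$$K_\mu\longmapsto\mu(t)\exp(\hbar(\lambda,\mu))\,q^{(\gamma-\rho,\mu)}.$$

Up to units, the Shapovalov determinant at depth $\beta$ is the product of the factors
$$\alpha(t)^2\exp(2\hbar(\lambda,\alpha))\,q^{2(\gamma,\alpha)}-q^{n(\alpha,\alpha)}\qquad(\alpha>0,\ n\ge1),$$
each raised to the value of Kostant's partition function at $\beta-n\alpha$ [DK, §1.9]. Such a factor vanishes exactly when $\langle\xi,\alpha^\vee\rangle=n$ and $\alpha(t)^2=\epsilon^{2(\lambda,\alpha)}$. These equalities force $\alpha(s)=1$. By (6),
$$\text{the factor vanishes}\iff\alpha\in\Psi^+\text{ and }\langle\xi,\alpha^\vee\rangle=n.\tag{7}$$
This is also the vanishing condition for the factors of the determinant of $\Delta^H(\xi)$.

**Proposition 5.** *The module $\Delta^q(\lambda)$ is projective in category $\mathcal O$. It has a quotient $X$ with $[X]=\sum_\beta a_\beta[\Delta^q(\lambda-\beta)]$.*

The proof is Soergel's method [So], in the deformed form used by Fiebig [Fi]. Futorny and Liu [FL, §4] establish a quantum version of Soergel's description of blocks. We give the comparison in the form needed here.

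*Proof.* We treat the categories $\mathcal O$ of $U_{\mathbb K}$ and of $\mathfrak h\otimes\mathbb K$ in parallel. In both, write $\Delta(\xi)$, $\xi\in\lambda+P$, for the Verma modules. Dominance and regularity refer to $\Psi$.

Let $S$ be the ring of formal power series over $\mathbb K$ in a weight $\omega$. Deform classical highest weights by adding $\omega$, and quantum ones by multiplying the value on $K_\mu$ by $\exp(\omega,\mu)$. Each vanishing factor in (7) becomes a unit times $h_\alpha=(\omega,\alpha)$. All other factors become units.

The Jantzen sum formula therefore gives linkage by $W_\Psi$-orbits in both theories. Let $\mathcal O_\xi$ be the deformed block of a dominant weight $\xi$. We use the usual formal consequences of the triangular decomposition (see [Fi]): projectives have Verma flags, BGG reciprocity holds, and Hom spaces between projectives are $S$-free and commute with base change. The module $\Delta(\xi)$ is projective, since $\xi$ is highest in its block.

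*Step 1: the structure functor.* Over $\mathbb K$, the antidominant Verma module is the only simple Verma module in the block. Every other simple module is a proper quotient of a rank one free module over the negative part of the algebra. That negative part is a Noetherian domain, so such a quotient has rank zero. By additivity of rank, the antidominant simple occurs exactly once in each Verma module of the block.

Its projective cover $\mathcal P_\xi$ over $S$ therefore contains each Verma module once. Put
$$\mathcal Z_\xi=\operatorname{End}\mathcal P_\xi,\qquad\mathbb V_\xi=\operatorname{Hom}(\mathcal P_\xi,-).$$

Localise and complete $S$ at a prime of height one, obtaining a ring $S'$. The block splits into blocks with one Verma module and, if the prime is $(h_\alpha)$ with $\alpha\in\Psi^+$, blocks indexed by pairs $\zeta>s_\alpha\zeta$.

For such a pair, the determinant formula shows that the cokernel of the map from $\Delta(\zeta)$ to its contragredient is the simple module $\Delta(s_\alpha\zeta)/h_\alpha$. Thus
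$$\operatorname{Ext}^1(\Delta(s_\alpha\zeta),\Delta(\zeta))=S'/h_\alpha.$$
The indecomposable projectives are $\Delta(\zeta)$ and the nonsplit extension $\mathcal P$. We have
$$\operatorname{End}\mathcal P=\{(a,b)\in S'\times S':a\equiv b\bmod h_\alpha\}.$$
The functor $\operatorname{Hom}(\mathcal P,-)$ sends $\Delta(\zeta)\subset\mathcal P$ to the ideal of pairs $(a,0)$. This inclusion generates $\operatorname{Hom}(\Delta(\zeta),\mathcal P)$, so the functor is fully faithful on these two projectives.

A free $S$-module is the intersection of its localisations at primes of height one. It follows that, in both theories,
$$\mathcal Z_\xi=\Big\{(z_\zeta)\in\prod_{\zeta\in W_\Psi\xi}S:\ z_\zeta\equiv z_{s_\alpha\zeta}\bmod h_\alpha\ \text{ for }\alpha\in\Psi^+\Big\},$$
and that $\mathbb V_\xi$ is fully faithful on projectives.

*Step 2: translation.* Let $\xi,\xi'\in\lambda+P$ be dominant, with $\xi$ regular. Let $V$ be the simple $G$-module with extremal weight $\xi'-\xi$. Use its quantisation in one theory and its restriction to $H$ in the other. Tensoring with $V$ and $V^*$ and projecting to blocks gives biadjoint functors
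$$\Theta:\mathcal O_\xi\to\mathcal O_{\xi'},\qquad\Theta^*:\mathcal O_{\xi'}\to\mathcal O_\xi.$$

For $w,w'\in W_\Psi$ we have $|w'\xi'-w\xi|>|\xi'-\xi|$ unless $w'\xi'=w\xi'$. Hence $\Theta\Delta(w\xi)=\Delta(w\xi')$. Likewise, $\Theta^*\Delta(\zeta)$ has a flag consisting of the $\Delta(w\xi)$ with $w\xi'=\zeta$, each once.

So $\Theta^*\mathcal P_{\xi'}$ is a projective containing each Verma module once, and therefore equals $\mathcal P_\xi$. Over the fraction field of $S$ one sees that the induced map $\mathcal Z_{\xi'}\to\mathcal Z_\xi$ is pullback along $w\xi\mapsto w\xi'$. Adjunction and Step 1 give, on projectives,
$$\mathbb V_{\xi'}\Theta\cong\operatorname{Res}\mathbb V_\xi,\qquad
\mathbb V_\xi\Theta^*\cong\operatorname{Hom}_{\mathcal Z_{\xi'}}(\mathcal Z_\xi,\mathbb V_{\xi'}(-)).\tag{8}$$

*Step 3: comparison.* Every coroot takes the value $1$ on $P$. So for each simple root of $\Psi$, the coset $\lambda+P$ contains a dominant weight lying on exactly that wall. Let $\theta_i=\Theta^*\Theta$ be the corresponding wall-crossing functors.

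For each $w\in W_\Psi$, apply the $\theta_i$ along a reduced word of $w$ to $\Delta(\xi)$, and then translate to $\mathcal O_\lambda$. The result is a projective with quotient $\Delta(w\lambda)$. The direct sum over $w$ is a projective generator, and $w=1$ gives $\Delta(\lambda)$.

By (8), these projectives have the same images under $\mathbb V_\lambda$ in the two theories. Step 1 identifies the endomorphism algebras of the generators. We obtain an $S$-linear equivalence of the two blocks that preserves $\Delta(\lambda)$. It also preserves the multiplicities $(\mathcal P:\Delta(\zeta))$, since these are the generic ranks of $\mathbb V_\lambda\mathcal P$ on the components of $\mathcal Z_\lambda$.

Reduce to $\mathbb K$, and let $X$ correspond to $X^H\otimes\mathbb K$. A module $X'$ of class $\sum c_\zeta[\Delta(\zeta)]$ satisfies
$$\dim\operatorname{Hom}(\mathcal P,X')=\sum c_\zeta\,(\mathcal P:\Delta(\zeta)).$$
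As $\mathcal P$ runs over the indecomposable projectives, this is a unitriangular system in the $c_\zeta$. So $X$ has the required class. ∎

The computation used in (4) now applies to $X$. For a finite-dimensional $G$-module $V$ with quantisation $V^q$, it gives
$$\dim_{\mathbb K}\operatorname{Hom}(V^q\otimes\Delta^q(\lambda),X)=\dim_{\mathbb C}\operatorname{Hom}_H(V,U(\mathfrak h)/I).\tag{9}$$

## 5. Counting at the root of unity

### 5.1. Growth at generic $q$

Let $U_R^{\rm res}$ be Lusztig's divided power form. All its modules below are integrable of type 1. We use these standard properties of the reflection equation algebra $\mathcal L_R$ ([DL, BR]; see also [GJS, LTV]).

* It is a $U_R^{\rm res}$-module algebra. There is an algebra map $\phi:\mathcal L_R\to U_R$, equivariant over $\mathbb K$ for the adjoint action. Its image contains $K_{-2\mu}$ for all dominant $\mu\in P$.
* Quantum Frobenius embeds $\mathbb C[G]$ as a central subalgebra of $\mathcal L_\epsilon=\mathcal L_R/\hbar$, over which $\mathcal L_\epsilon$ is a finite module. The algebra $U^{\rm res}_\epsilon$ acts on $\mathbb C[G]$ by the Frobenius pullback of conjugation.
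* We have $\phi(\mathbb C[G])\subset Z_0$, and $\eta\circ\phi$ is evaluation at a point of $\mathcal C_\eta$.

Some conventions give the inverse class in the last statement. Composing the embedding of $\mathbb C[G]$ with inversion removes this difference.

The map $\mathcal L_\epsilon\to U_\eta$ is onto. Indeed, since $\ell$ is odd and the $K_\mu^\ell$ are scalars, the image contains every $K_\mu$. Applying $\operatorname{ad}E_i$ and $\operatorname{ad}F_i$ to $K_{-2\varpi_i}$ shows that it also contains $E_i$ and $F_i$.

Let $A_R$ be the image of $\mathcal L_R$ in $\operatorname{End}_{\mathbb K}X$. It is an $R$-torsion-free $U_R^{\rm res}$-module algebra. Put $A_{\mathbb K}=A_R\otimes\mathbb K$ and $A_\epsilon=A_R/\hbar A_R$.

Call $\langle\mu,2\rho^\vee\rangle$ the *height* of a weight $\mu$. Let $\mathcal M$ be a rational $G$-module or an integrable $U_{\mathbb K}$-module. Write $\mathcal M_{\le n}$ for the sum of its simple submodules whose highest weights have height at most $n$, and put $f_{\mathcal M}(n)=\dim\mathcal M_{\le n}$. For a conjugacy class $\mathcal C'$, abbreviate $f_{\mathcal C'}=f_{\mathbb C[\overline{\mathcal C'}]}$.

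**Lemma 6.** *Let $\mathcal M\ne0$ be a finitely generated $G$-equivariant $\mathbb C[\overline{\mathcal C'}]$-module whose support has dimension $m$. For large $n$, the ratio $f_{\mathcal M}(n)/n^m$ lies between two positive constants.*

*Proof.* Finite-dimensional $G$-stable generating spaces for the algebra and the module give a filtration $\mathcal M^{(n)}$ with Hilbert polynomial of degree $m$. Clearly $\mathcal M^{(n)}\subset\mathcal M_{\le cn+c}$ for some $c$.

By the Hadziev–Grosshans theorem [Gr], $\mathbb C[\overline{\mathcal C'}]^{N^+}$ is finitely generated and $\mathcal M^{N^+}$ is a finite module over it. The only $G$-invariant functions are constants, so the algebra generators may be taken to have positive height. A highest weight vector of height at most $n$ is then a combination of module generators multiplied by at most $n$ algebra generators. Hence $\mathcal M_{\le n}\subset\mathcal M^{(c'n+c')}$ for some $c'$. ∎

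**Lemma 7.** *We have $f_{A_{\mathbb K}}(n)\le f_{\mathcal C}(n)+o(n^{2d})$.*

*Proof.* The algebra $A_{\mathbb K}$ embeds equivariantly in $\operatorname{Hom}_{\mathbb K}(\Delta^q(\lambda),X)$. By (9) and Frobenius reciprocity, its multiplicities are at most those of the $G$-module
$$\mathcal M=\operatorname{Ind}_H^G\operatorname{gr}(U(\mathfrak h)/I).$$

Filter $\operatorname{gr}(U(\mathfrak h)/I)$ by the powers of its nilradical. The first quotient is $\mathbb C[\overline{\mathbb O}]$. Because $I$ is multiplicity free, all other quotients are supported on $\overline{\mathbb O}\setminus\mathbb O$.

Jordan decomposition identifies $\overline{\mathcal C}$ with $G\times^H\overline{\mathbb O}$. So $\mathcal M$ has a finite filtration with one quotient $\mathbb C[\overline{\mathcal C}]$, and the other quotients are equivariant coherent modules with support of dimension less than $2d$. Apply Lemma 6. ∎

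### 5.2. Specialisation

**Lemma 8.** *There is a constant $c$ with the following property. If $N\subset A_\epsilon$ is a finite-dimensional $U_\epsilon^{\rm res}$-submodule all of whose weights have height at most $n$, then $\dim N\le f_{A_{\mathbb K}}(n+c)$.*

*Proof.* Let $\mathrm{St}_R$ be the Weyl module of highest weight $(\ell-1)\rho$, and let $c_0$ be the height of this weight. The Steinberg module $\mathrm{St}_\epsilon$ is projective and injective among finite-dimensional integrable modules [APW, AW]. So is its tensor product with any such module.

Choose a submodule $E\subset A_R$, free of finite rank over $R$, whose image in $A_\epsilon$ contains $N$. Then $N$ is a subquotient of $E/\hbar E$. Hence $\mathrm{St}_\epsilon\otimes N$ is isomorphic to a direct summand of $\mathrm{St}_\epsilon\otimes(E/\hbar E)$.

The latter module has no self-extensions, so its endomorphisms lift to $\mathrm{St}_R\otimes E$. Idempotents lift because $R$ is complete. We obtain a submodule
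$$N'\subset\mathrm{St}_{\mathbb K}\otimes A_{\mathbb K}$$
with the same character as $\mathrm{St}_\epsilon\otimes N$.

The image of the contraction map $\mathrm{St}_{\mathbb K}^*\otimes N'\to A_{\mathbb K}$ is a submodule whose weights have height at most $n+2c_0$. Thus $N'\subset\mathrm{St}_{\mathbb K}\otimes(A_{\mathbb K})_{\le n+2c_0}$. Compare dimensions and cancel $\dim\mathrm{St}$. ∎

For $g\in G$, let $r(g)$ be the dimension of the fibre at $g$ of the finite $\mathbb C[G]$-module $A_\epsilon$.

**Lemma 9.** *If $r(g)>0$, the class of $g$ has dimension at most $2d$. If $g\in\mathcal C$, then $r(g)\le\ell^{2d}$.*

*Proof.* The small quantum group acts trivially on $\mathbb C[G]$. By the coproduct formula, the operators $E_i^{(\ell)}$ and $F_i^{(\ell)}$ on $A_\epsilon$ therefore satisfy the Leibniz rule over the corresponding conjugation vector fields on $G$. A derivation that lifts to a module preserves its Fitting ideals. So these ideals are $G$-stable, and $r$ is constant on each conjugacy class.

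Let $\mathcal C'$ be a class on which $r$ has the value $r'$. Choose $r'$ elements of $A_\epsilon$ that are independent at the generic point of $\mathcal C'$, and a finite-dimensional submodule $E\subset A_\epsilon$ containing them. Choose a $G$-submodule $C_n\subset\mathbb C[G]$ mapping isomorphically onto $\mathbb C[\overline{\mathcal C'}]_{\le n}$.

The submodule $C_nE\subset A_\epsilon$ has dimension at least $r'f_{\mathcal C'}(n)$. Frobenius multiplies weights by $\ell$, so its weights have height at most $\ell n+O(1)$. Lemmas 8 and 7 give a constant $c'$ with
$$r'f_{\mathcal C'}(n)\le f_{\mathcal C}(\ell n+c')+o(n^{2d}).$$

The first assertion follows from Lemma 6. For the second, take $\mathcal C'=\mathcal C$. The number $\kappa=\limsup f_{\mathcal C}(n)/n^{2d}$ is finite and positive by Lemma 6. Dividing by $n^{2d}$ gives $r'\kappa\le\ell^{2d}\kappa$. ∎

**Proposition 10.** *If (6) holds and $\mathcal C_\eta=\mathcal C$, then $U_\eta$ has a simple module of dimension at most $\ell^d$.*

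*Proof.* Let $X_R\subset X$ be the $U_R$-submodule generated by the highest weight vector. Its weight spaces are lattices in those of $X$. Thus $X_\epsilon=X_R/\hbar X_R$ is a cyclic graded $U_\epsilon^-$-module with $k_{X_\epsilon}=k$.

The central elements $E_\alpha^\ell$ act on $X_\epsilon$ by zero, and $K_\mu^\ell$ acts by $\mu(\tau)$ for some $\tau$ with $\tau^2=s$. So its support lies in $\Omega_\tau$. By (5) and Lemma 1, this support has dimension $d$.

Let $\eta$ lie in the support, and let $V$ be a simple quotient of the fibre of $X_\epsilon$ at $\eta$. The composite
$$\mathcal L_\epsilon\to U_\eta\to\operatorname{End}V$$
is onto. It factors through the fibre of $A_\epsilon$ at a point $g\in\mathcal C_\eta$. Hence
$$(\dim V)^2\le r(g).\tag{10}$$

In particular, Lemma 9 gives $\dim\mathcal C_\eta\le2d$ throughout the support. By (1), the support lies in the union of the varieties $\mathfrak m\times(\mathbb O'\cap\mathfrak n)$ with $\dim\mathbb O'\le\dim\mathbb O$. Its $d$-dimensional components are therefore of the form $\mathfrak m\times Y$, with $Y$ an orbital variety. Lemma 1 gives
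$$\sum_Ym_{\mathfrak m\times Y}(X_\epsilon)\,J_Y=\ell^d\operatorname{in}(k).$$

By (3) and (5), an orbital variety of $\mathbb O$ itself occurs on the left. So the support contains an $\eta$ with $\mathcal C_\eta=\mathcal C$. For this $\eta$, (10) and Lemma 9 give $\dim V\le\ell^d$. All reduced algebras over $\mathcal C$ are isomorphic, which finishes the proof. ∎

### 5.3. Existence in Theorem B and Corollary C

Let $\ell$ be good and prime to $|M/Q|$. Then $M/\mathbb Z\Psi$ has no torsion at primes dividing $\ell$, so
$$\ell M\cap\mathbb Z\Psi=\ell\,\mathbb Z\Psi.$$
Consider the characters $\ell\mu\mapsto\mu(s)$ of $\ell M$ and $\beta\mapsto\epsilon^{2(\lambda,\beta)}$ of $\mathbb Z\Psi$. Both are trivial on this intersection. They therefore extend to a common character of $P$, which we write as $t^2$ with $t\in T$.

Suppose $M=P$, so that $\ell$ is very good. Then $t$ satisfies (6). Proposition 10 and Theorem A give a simple module of dimension exactly $\ell^d$, and no smaller nonzero module. This proves sufficiency and the formula in Theorem B.

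For general $M$, the element $s'=t^{2\ell}$ agrees with $s$ on $M$. So it has the same centraliser $H$, and the same image in the quotient $G_M$ of $G$ with character lattice $M$. Proposition 10 and Theorem A give a small module over the class of $s'\exp e$. Restrict it to $U_\epsilon^M$. The algebra $U^M_\eta$ depends only on the associated class in $G_M$ [CS, §3.4], so Corollary C follows. ∎

## 6. Necessity of the condition on $\ell$

**Proposition 11.** *Let $s\in T$ and $H=Z_G(s)$. If there is a small module over the class of $s$, then $s$ is an $\ell$-th power in $Z(H)$.*

*Proof.* Take $\eta$ over $s$ with $\eta(E_\alpha^\ell)=\eta(F_\alpha^\ell)=0$. Every simple $U_\eta$-module $V$ is a highest weight module. It has a $Q$-grading such that $K_\mu$ acts on $V_\beta$ by $\mu(t)\epsilon^{(\mu,\beta)}$, for some $t\in T$ with $t^{2\ell}=s$.

Twisting by Lusztig's braid automorphisms preserves this kind of module, and changes $t$ and $\operatorname{ch}V$ by the corresponding Weyl group element. So in a statement about a single root, we may assume that the root is simple.

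Suppose $\alpha(s)\ne1$. Then every graded composition factor of $V$ for the rank one subalgebra attached to $\alpha$ is a string of length $\ell$. Hence $1+x^\alpha+\dots+x^{(\ell-1)\alpha}$ divides $\operatorname{ch}V$. For distinct positive roots, these polynomials are coprime in $\mathbb Z[Q]$. Therefore
$$\operatorname{ch}V=\chi\prod_{\alpha\in\Phi^+\setminus\Phi_H}(1+x^\alpha+\dots+x^{(\ell-1)\alpha}),\qquad\chi\in\mathbb Z[Q].$$

If a small module exists, it follows that it is simple and that $\chi(1)=1$. The barycentre of a character is additive under products. That of $\chi$ lies in $Q$, because $\chi(1)=1$. That of each other factor is $\frac{\ell-1}2\alpha\in Q$. After shifting the grading and changing $t$ accordingly, we may assume that $\operatorname{ch}V$ has barycentre $0$.

Now suppose $\alpha(s)=1$, with $\alpha$ simple. Let $v$ be a highest weight vector, of degree $\beta$. Write $K_\alpha^2v=\epsilon^{m(\alpha,\alpha)}v$ with $0\le m<\ell$. Then $F_\alpha^mv\ne0$ and $F_\alpha^{m+1}v=0$.

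In the twist of $V$ by the braid automorphism of $\alpha$, the vector $F_\alpha^mv$ is a highest weight vector. Its degree is
$$s_\alpha(\beta-m\alpha)=\beta+(m-\langle\beta,\alpha^\vee\rangle)\alpha,$$
and every $K_\mu^2$ has the same eigenvalue on it as on $v$ in $V$. Changing the signs of the $K_\mu$ extends to a degree-preserving automorphism of $U_\epsilon$. So the characters of these two simple modules differ by the shift $(m-\langle\beta,\alpha^\vee\rangle)\alpha$.

Both characters have barycentre $0$. Thus $m=\langle\beta,\alpha^\vee\rangle$, which means $\alpha(t)^2=1$. This holds for all $\alpha\in\Phi_H$, so $t^2\in Z(H)$ and $s=(t^2)^\ell$. ∎

Suppose that $\ell$ is not very good. There are two cases.

If $(\ell,|P/Q|)>1$, choose $s\in Z(G)$ that is not an $\ell$-th power in $Z(G)$. This is the central obstruction of [CS].

Otherwise an odd bad prime $p$ divides $\ell$. It is the coefficient of some simple root $\alpha_j$ in the highest root. Choose $s\in T$ with $\alpha_j(s)$ a primitive $p$-th root of unity and $\alpha_i(s)=1$ for $i\ne j$. Then $\Phi_H$ contains the highest root and all $\alpha_i$ with $i\ne j$, so $pQ\subset\mathbb Z\Phi_H$. Every $\ell$-th power in $Z(H)$ is therefore central in $G$, whereas $s$ is not.

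In both cases, Proposition 11 shows that there is no small module over the class of $s$. This completes the proof of Theorem B. ∎
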